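\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Pc}{\mathcal P}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ska}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

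\begin{document}
\title[The Optimal ABP Exponent For Stable Operators]{The Aleksandrov-Bakelman-Pucci Estimate With The Optimal Exponent For Stable Operators Of Order $1/k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Aleksandrov-Bakelman-Pucci estimate for symmetric stable operators of order $\al=\frac12,\frac13,\frac14,\dots$ in $\R^n$ whose jump directions depend arbitrarily on the point. It holds with a right hand side in $L^p$ for every $p>n/\al$, which is the optimal range already for the fractional Laplacian. The kernels may be singular, no upper bound is assumed, and ellipticity enters only through an affine invariant weight. The proof lifts the problem to a quaternionic Monge-Amp\`ere equation. For all other orders below $\frac12$ we obtain the estimate with a small loss of derivatives.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

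The regularity theory of second order equations with measurable coefficients rests on the Aleksandrov-Bakelman-Pucci (ABP) estimate: if $a_{ij}(x)u_{ij}\ge -f$ in $B_1$, $f\geq0$, and $u\le0$ on $\partial B_1$, then
\begin{equation}\label{eq:classical}
\sup_{B_1}u\le C(n)\norm{f/(\det a)^{1/n}}_{L^n(B_1)}.
\end{equation}
For integro-differential equations with strong directional dependence, Kassmann, Rang and Schwab \cite{KRS} worked with a substitute that involves suprema of $f$ over cubes. They pointed out that estimates by an $L^p$ norm of $f$ were largely open. Here we prove such an estimate, with the best possible range of $p$ and with the counterpart of the determinant, for an infinite sequence of orders and in every dimension.

Let $\del^{}$%
$\delta^2_hu(x)=u(x+h)+u(x-h)-2u(x)$. For a finite nonnegative measure $\mu$ on $\Sp^{n-1}$, with total mass $|\mu|$, put
\begin{equation}\label{eq:L}
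\Delta_\theta u(x)=\int_0^\infty\delta^2_{t\theta}u(x)\frac{dt}{t^{1+\al}},\qquad
L_\mu u(x)=\int_{\Sp^{n-1}}\Delta_\theta u(x)\,\mu(d\theta).
\end{equation}
These are the generators of all symmetric $\al$-stable processes. They include the fractional Laplacian, the homogeneous kernels of \cite{KRS}, which are bounded below only on a cone, and sums of one-dimensional operators. We let $\mu$ depend on $x$ and on the unknown in an arbitrary way, and therefore work with the extremal operator of a class $\A$ of measures,
\[
M^+_\A u(x)=\sup_{\mu\in\A}L_\mu u(x).
\]
The only quantity that we require to be controlled is
\begin{equation}\label{eq:D}
\D(\mu)=\inf_{A\in SL_n(\R)}\int_{\Sp^{n-1}}|A\theta|^\al\mu(d\theta).
\end{equation}
For $\al=2$ this is $n\det(\int\theta\theta^T\mu(d\theta))^{1/n}$, the weight in \eqref{eq:classical}. In general
\begin{equation}\label{eq:Dbounds}
\inf_{|\xi|=1}\int\ska{\xi,\theta}^2\mu(d\theta)\le\D(\mu)\le|\mu|,
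\end{equation}
because each $A\in SL_n(\R)$ has $\norm A\ge1$ and satisfies $|A\theta|\ge\norm A|\ska{\xi,\theta}|$ for some unit vector $\xi$. The main result is the following.

\begin{thm}[ABP Estimate]\label{thm:abp}
Let $n\ge1$, let $\al=1/k$ with an integer $k\ge2$, and let $p>n/\al$. Let $\A$ be any class of measures with $\D(\mu)\ge\lambda>0$ for all $\mu\in\A$. Let $\Omega\subset B_R$ be open and let $f\ge0$ be bounded and upper semicontinuous in $\Omega$. If $u$ is bounded and upper semicontinuous in $\R^n$ and $M^+_\A u\ge-f$ in $\Omega$ in the viscosity sense, then
\begin{equation}\label{eq:abp}
\sup_\Omega u\le\sup_{\R^n\setminus\Omega}u+\frac{C}{\lambda}R^{\al-n/p}\norm f_{L^p(\Omega)},
\end{equation}
where $C$ depends only on $n$, $k$ and $p$.
\end{thm}

It comes from a single barrier that serves all the operators \eqref{eq:L} at once.

\begin{thm}[Universal Barrier]\label{thm:barrier}
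Let $n,\al,p$ be as above. For every nonnegative $f\in C_c^\infty(B_1)$ there is $v\in C_b^\infty(\R^n)$ with $\norm v_\infty\le C(n,k,p)\norm f_p$ such that
\begin{equation}\label{eq:barrier}
L_\mu v\ge\D(\mu)f+|\mu|\,\norm f_p\quad\text{in }\overline{B_1},\quad\text{for every }\mu.
\end{equation}
\end{thm}

In particular we obtain the analogues of \eqref{eq:classical} and of Krylov's estimate for stochastic integrals \cite[Chapter 2]{Krylov}.

\begin{cor}[Linear Equations And Stochastic Integrals]\label{cor:linear}
Let $n,\al,p,\Omega,R$ be as in Theorem \ref{thm:abp}. The following hold with $C=C(n,k,p)$.

\textup{(i)} If $u\in C^2(\Omega)\cap C_b(\R^n)$, $f\geq0$, and $L_{\mu_x}u(x)\ge-f(x)$ with $\D(\mu_x)>0$ for a.e.\ $x\in\Omega$, where $f$ and $x\mapsto\mu_x$ are measurable, then
\[
\sup_\Omega u\le\sup_{\R^n\setminus\Omega}u+CR^{\al-n/p}\norm{f/\D(\mu_\cdot)}_{L^p(\Omega)}.
\]

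\textup{(ii)} Let $S$ be the L\'evy process generated by $L_\mu$, where $\D(\mu)>0$. Let $A_t$ be a locally bounded predictable process of $n\times n$ matrices, and let $\tau$ be the exit time of $x_t=x_0+\int_0^tA_s\,dS_s$ from $B_R$. Then for all Borel $f\ge0$,
\[
\EE\int_0^\tau|\det A_t|^{\al/n}f(x_t)\,dt\le\frac{C}{\D(\mu)}R^{\al-n/p}\norm f_{L^p(B_R)}.
\]
\end{cor}

\begin{rem}
Estimate \eqref{eq:abp} fails for $p=n/\al$ even for the fractional Laplacian, see Section \ref{sec:sharp}. So for these orders the Green function of any operator with $\D(\mu_x)\ge\lambda$ lies in $L^q$ for all $q<n/(n-\al)$, exactly as $|x|^{\al-n}$ does. Second order equations behave differently: for $n\geq2$ their critical exponent increases from $n/2$ to $n$ as the ellipticity ratio grows, see \cite{CTW}.
\end{rem}

\begin{rem}
Theorem \ref{thm:barrier} lets one remove an $L^p$ right hand side from a nonlinear equation. If $w\ge0$ and $\inf_{\mu\in\A}L_\mu w\le f$, and $v$ is the barrier for $f/\lambda$, then $w-v+\norm v_\infty$ is a supersolution of the homogeneous equation that lies between $w$ and $w+C\norm f_p/\lambda$. Thus, for homogeneous kernels of order $1/k$, the point to measure estimate \cite[Lemma 6.1]{KRS} needs the right hand side to be small only in $L^p$, $p>n/\al$.
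\end{rem}

The restriction to $\al=1/k$ comes from a dimension count, explained in Section \ref{sec:background}. We do not know whether Theorem \ref{thm:abp} is true for the other orders below one. Below $\frac12$ we can prove it with a loss of derivatives.

\begin{cor}[Other Orders]\label{cor:other}
Let $n,\al,p,\A$ be as in Theorem \ref{thm:abp}, let $0<\beta<\al$ and $\al-\beta<\sigma<1$. Write $L^\beta_\mu$ for \eqref{eq:L} with $\beta$ in place of $\al$. If $0\le f\in C_c(B_2)$ and $u$ is a bounded upper semicontinuous viscosity solution of $\sup_{\mu\in\A}L^\beta_\mu u\ge-f$ in $B_1$, then
\[
\sup_{B_1}u\le\sup_{\R^n\setminus B_1}u+\frac{C(n,k,p,\beta,\sigma)}{\lambda}\norm f_{W^{\sigma,p}(\R^n)}.
\]
\end{cor}

For every $\beta<\frac12$ one can choose $k$ with $0<\al-\beta\le\beta^2/(1-\beta)$. The limiting pair $(\sigma,p)=(\al-\beta,n/\al)$ lies on the line $\sigma+\beta=n/p$ dictated by scaling.

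Section \ref{sec:background} discusses earlier work and the method. Section \ref{sec:prelim} fixes notation and states the one deep result that we quote, Alesker's existence theorem. Section \ref{sec:extension} realizes $\Delta_\theta$ as the trace of a diffusion in a larger space, and Section \ref{sec:uniform} bounds solutions of the Monge-Amp\`ere equation on that space. The two are combined in Section \ref{sec:barrier}. Section \ref{sec:appendix} contains the example for $p=n/\al$ and the proof of Corollary \ref{cor:other}.

\section{Background}\label{sec:background}

The finite cube substitute for \eqref{eq:classical} is due to Caffarelli and Silvestre \cite{CS09}. The first true integral estimate is that of Guillen and Schwab \cite{GS}, who bound $\sup u$ by $\norm f_\infty^{1-\al/2}\norm f_n^{\al/2}$ for the kernels $\ska{a(x)h,h}|h|^{-n-\al-2}$. For this finite dimensional family, Kitano \cite{Ki1,Ki2} removed the $L^\infty$ norm in a range of exponents. The question for general kernels is raised in \cite{GS} and in \cite[Section 3.6]{FR}.

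Some structure of the kernel is necessary. Jiang and Xu \cite{JX} showed that no $L^p$ estimate with $p<\infty$ holds for kernels that are merely comparable to $|h|^{-n-\al}$, and Foondun \cite{Fo} showed the same for operators of variable order. (The paper \cite{Fo} also cites a manuscript with a positive result under extra conditions, which we have not seen.) The closest positive result is that of Hao and Zhang \cite{HZ}. For every $\al\in(0,2)$, and even for kinetic equations, they prove space-time Krylov and ABP estimates for homogeneous and nearly homogeneous kernels with $\lambda\mu_0\le\mu_x\le\Lambda\mu_0$, where $\mu_0$ is fixed. Their exponent is large and depends on $\lambda$, $\Lambda$ and $\mu_0$. Theorem \ref{thm:abp} is elliptic and covers fewer orders. In exchange it gives the optimal exponent, has no $\Lambda$, and allows the $\mu_x$ to be mutually singular, as happens when the cone in \cite{KRS} turns with $x$.

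We follow the classical plan of constructing a barrier from a Monge-Amp\`ere type equation, see \cite{Krylov} and, for Hessian equations, \cite{KT}. The difficulty is to find the equation. A single operator $\Delta_\theta$ is the trace of a local one \cite{MO,CS07}, but that local operator has a singular drift, which does not fit a determinant. Suppose instead that an equation of degree $m$ on $\R^n\times\R^N$ has the right hand side $f(x)^m\delta_0(y)$. By scaling its solutions should grow like $f(x)|y|^{2-N/m}$, as the fundamental solutions of Hessian equations do \cite{TW}. We construct such an equation with
\[
m=kn,\qquad N=(2k-1)n,\qquad\text{so that}\qquad 2-\frac Nm=\frac1k=\al,\qquad m=\frac n\al .
\]
It is the quaternionic Monge-Amp\`ere equation for functions that depend on only half of the real variables, with a different complex structure in each of $k$ blocks. The main new point is that for each $\theta$ there is an explicit martingale, adapted to this equation, whose trace on $\{y=0\}$ is generated by $\Delta_\theta$. A classical relative is the complex Monge-Amp\`ere measure carried by $\R^n\subset\mathbb C^n$, see \cite{BT}.

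The bound for the solution is of the type proved by Ko\l odziej \cite{Ko}; see \cite{Sr} for the quaternionic case. Our proof of Proposition \ref{prop:bounded} is a variant of the auxiliary equation method of Chen and Cheng \cite{CC} and Guo, Phong and Tong \cite{GPT}, with an integrability hypothesis as in Guedj and Lu \cite{GL}. What has to be added is a trace estimate that verifies this hypothesis for measures concentrating on $\{y=0\}$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $k\ge2$, $\al=1/k$, $m=kn$, $N=(2k-1)n$ and $p>m$. Positive constants $c,C$ depend only on $n,k,p$ unless a subscript says otherwise. The space $C_b^\infty$ consists of the functions that are bounded together with all their derivatives.

The quaternions $\HH$ carry the inner product $\ska{a,b}=\Re(\bar ab)$. We identify $\Im\HH$ with $\R^3$, with basis $\mathbf i_1,\mathbf i_2,\mathbf i_3$. Fix unit vectors $J_1,\dots,J_k$ in the span of $\mathbf i_1,\mathbf i_2$, no two of them parallel, and put
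\begin{gather*}
\mathbb C_j=\R+\R J_j,\qquad E=\mathbb C_1\times\dots\times\mathbb C_k\subset\HH^k,\\
e=k^{-1/2}(1,\dots,1),\qquad E_0=\Big\{w\in E:\ \sum_j\Re w_j=0\Big\}.
\end{gather*}
We work in $E^n=\R^n\otimes E\subset\R^n\otimes\HH^k=\HH^m$, which has real dimension $2m$. It is the orthogonal sum of $\R^n\otimes e$ and $Y=\R^n\otimes E_0$, and $\dim Y=N$. We write its points as $z=(x,y)=x\otimes e+y$. A matrix $A\in SL_n(\R)$ acts on the factor $\R^n$. It preserves this splitting and Lebesgue measure on both summands.

Let $\pi_j:\HH\to\mathbb C_j$ be the orthogonal projection, and note that $\pi_j(w\zeta)=w\pi_j(\zeta)$ for $w\in\mathbb C_j$. The orthogonal projections $\HH^k\to E$ and $\HH^m\to E^n$ are both called $\pi$. A function on $E^n$ is \emph{periodic} if it has period $4$ in each $x_i$ and in each of $N$ fixed orthonormal coordinates of $Y$. Its mean is $\fint$, and $Q=[-2,2]^n$.

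\subsection{Definitions}
We use only the following property of a viscosity solution of $M_\A^+u\ge-f$ in $\Omega$: if $\phi\in C_b^\infty(\R^n)$ and $u-\phi$ has a global maximum at $x\in\Omega$, then $M^+_\A\phi(x)\ge-f(x)$. It is implied by the definition in \cite{CS09}, and it makes sense for unbounded classes $\A$.

\subsection{The Quaternionic Monge-Amp\`ere Equation}
We refer to \cite{Al03} for linear algebra. A quaternionic $m\times m$ matrix $P=P^*$ has $m$ real eigenvalues. Their product is the Moore determinant $\det P$, which is the usual determinant when $P$ is real. With $\ska{P,P'}=\Re\operatorname{tr}(PP')$ one has $\ph^*P\ph=\ska{P,\ph\ph^*}$ and
\begin{equation}\label{eq:amgm}
\ska{P,P'}\ge m(\det P)^{1/m}(\det P')^{1/m}\qquad\text{for }P,P'\ge0.
\end{equation}
The function $\det^{1/m}$ is concave and increasing on nonnegative matrices.

For $U\in C^2(E^n)$ let $\Hs U$ be the quaternionic Hessian of $U\circ\pi$. This is the self-adjoint matrix defined by
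\begin{equation}\label{eq:hess}
\ph^*\Hs U(z)\ph=\Delta_\zeta\big[U(z+\pi(\ph\zeta))\big]_{\zeta=0},\qquad\ph\in\HH^m,
\end{equation}
where $\Delta_\zeta$ is the Laplacian in $\zeta\in\HH=\R^4$. It follows from \eqref{eq:hess} that the trace of $\Hs U$ is the Laplacian of $U$, that $\Hs(|z|^2/4)=I$, and that $\Hs U\ge0$ at a minimum point. Define
\[
\Pc=\{U\in C^\infty(E^n):\ U\text{ is periodic},\ I+\Hs U\ge0,\ \max U=0\}.
\]

\begin{thm}[Alesker]\label{thm:alesker}
For every smooth periodic $F>0$ on $E^n$ with $\fint F=1$ there is $U\in\Pc$ with $\det(I+\Hs U)=F$.
\end{thm}

Indeed, Alesker \cite{Al13} solved the quaternionic Calabi problem on compact flat hyperk\"ahler manifolds; see also \cite{DS}. For a flat torus $\HH^m/\Gamma$ his theorem says that each smooth positive function of mean one equals $\det(I+\operatorname{Hess}_\HH\tilde U)$ for a smooth $\tilde U$ with $I+\operatorname{Hess}_\HH\tilde U>0$. The solution is unique up to a constant \cite{AV}. Apply this to $F\circ\pi$, taking for $\Gamma$ the sum of our period lattice and any lattice in $\ker\pi$. By uniqueness, the solution with maximum zero is invariant under translations in $\ker\pi$, so it has the form $U\circ\pi$.

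\subsection{The Weight}
For $A\in SL_n(\R)$ put
\[
\D_A(\mu)=\det\Big(\int\theta\theta^T|A\theta|^{\al-2}\mu(d\theta)\Big)^{1/n}.
\]
The next lemma is a form of Lewis's change of density \cite{Le}.

\begin{lem}\label{lem:lewis}
If $\D(\mu)>0$, then $\D(\mu)=n\D_A(\mu)$ for some $A\in SL_n(\R)$.
\end{lem}

\begin{proof}
The measure $\mu$ is not carried by a hyperplane, since contracting that hyperplane would give $\D(\mu)=0$. Hence $\int|A\theta|^\al d\mu\ge c_\mu\norm A^\al$, and the infimum in \eqref{eq:D} is attained at some $A$. Differentiating along $e^{tB}A$ with $\operatorname{tr}B=0$ shows that $\int(A\theta)(A\theta)^T|A\theta|^{\al-2}d\mu$ is a multiple of the identity. Its trace is $\D(\mu)$ and its determinant is $\D_A(\mu)^n$.
\end{proof}

\section{An Extension Problem For The Order $1/k$}\label{sec:extension}

The purpose of this section is to convert a lower bound for $\Hs U$ into a lower bound for the nonlocal operators of $U(\cdot,0)$.

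\begin{prop}[Trace Inequality]\label{prop:trace}
There is a constant $\kappa=\kappa(k)\ge0$ with the following property. Let $U\in C_b^\infty(E^n)$ satisfy $I+\Hs U\ge0$. Let $x\in\R^n$, $\theta\in\Sp^{n-1}$ and $0<\rho\le1$. Suppose that a constant matrix $P\ge0$ satisfies
\[
I+\Hs U\ge P\quad\text{on}\quad\{(x,0)+\theta\otimes w:\ w\in E,\ |w|\le\rho\}.
\]
Then
\[
\kappa\,\Delta_\theta[U(\cdot,0)](x)\ge c\rho^{2-\al}\ska{P,\theta\theta^T\otimes I_k}-C(1+\norm U_\infty).
\]
\end{prop}

We prove it after three lemmas.

\subsection{The Martingale}
On $\R^3\setminus\{0\}$ consider the multipoles
\[
h_j(\omega)=\Big(\prod_{l\ne j}\partial_{J_l}\Big)\frac1{|\omega|},\qquad j=1,\dots,k.
\]
They are harmonic and homogeneous of degree $-k$, and $h=\partial_{J_j}h_j$ does not depend on $j$. Regard $\nabla h_j$ as an imaginary quaternion and put
\[
a_j=-(\nabla h_j)J_j,\qquad\ph=(\bar a_1,\dots,\bar a_k)\in\HH^k,\qquad a_w=\ph^*w=\sum_ja_jw_j\quad(w\in\HH^k).
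\]

\begin{lem}\label{lem:algebra}
\textup{(i)} The matrix $\fint_{\Sp^2}\ph\ph^*$ is positive definite.

\textup{(ii)} For $w\in E_0$ one has $a_w=\nabla h_w$, where $h_w$ is real, harmonic, homogeneous of degree $-k$, and linear in $w$.

\textup{(iii)} Define $\Psi:\Sp^2\to E_0$ by $\ska{w,\Psi(\nu)}=h_w(\nu)$ for $w\in E_0$. Then the values of $\Psi$ span $E_0$.
\end{lem}

\begin{proof}
Let $\mathsf D=\mathbf i_1\partial_1+\mathbf i_2\partial_2+\mathbf i_3\partial_3$ act from the left. It commutes with right multiplication by constants, and $-\mathsf D^2$ is the Laplacian. On imaginary valued fields $\mathsf Da=-\operatorname{div}a+\operatorname{curl}a$. We have $a_w=\mathsf Dg$ with $g=-\sum_jh_jJ_jw_j$, and so $\mathsf Da_w=0$.

(i) Suppose that $a_w=0$ on $\Sp^2$, hence everywhere. Since $g$ is even in $\omega_3$, the part of $\mathsf Dg$ that is odd in $\omega_3$ is $\mathbf i_3\partial_3g$. Thus $\partial_3g=0$, and $g=0$ because $g$ decays at infinity. Take the Fourier transform of each real component of $g$ on the plane $\{\omega_3=1\}$, where $1/|\omega|$ has the transform $2\pi e^{-|\xi|}/|\xi|$. This gives
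\[
\sum_jJ_jw_j\prod_{l\ne j}\ska{J_l,\xi}=0\qquad\text{for all }\xi\in\R^2.
\]
Choosing $\xi\ne0$ orthogonal to $J_j$ yields $w_j=0$.

(ii) We have $\Re a_j=\ska{\nabla h_j,J_j}=h$ and $\Re(a_jJ_j)=\Re\nabla h_j=0$. Hence $\Re a_w=h\sum_j\Re w_j$ for $w\in E$, and this vanishes for $w\in E_0$. Then $\mathsf Da_w=0$ says that the vector field $a_w$ has no divergence and no curl. It is homogeneous of degree $-k-1$, so $h_w=-\frac1k\ska{\omega,a_w}$ has the stated properties.

(iii) If $w\in E_0$ is orthogonal to all $\Psi(\nu)$, then $h_w=0$. So $a_w=0$, and $w=0$ by (i).
\end{proof}

Let $B$ be a standard Brownian motion in $\HH$ and $B'=\Im B$. Define a diffusion $(r_t,\nu_t)$ in $(0,\infty)\times\Sp^2$ by
\begin{equation}\label{eq:sde}
dr=-k\ska{\nu,dB'}+\frac{k(k-1)}{2r}dt,\qquad
d\nu=\frac{dB'-\ska{\nu,dB'}\nu}{r}-\frac{\nu}{r^2}dt .
\end{equation}
Then $r/k$ is a Bessel process of dimension $2-\al$, so it reaches zero at an almost surely finite time $T$. The process $\nu$ is a spherical Brownian motion run at speed $r^{-2}$, and it has zero covariation with $r$. For $t\le T$ put
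\[
Z_t=r_0\Psi(\nu_0)+\int_0^t\pi\big(\ph(\nu)\,dB\big)\in E,\qquad X_t=\ska{e,Z_t}.
\]
By \eqref{eq:hess} and It\^o's formula, for $U\in C^2(E^n)$, $z\in E^n$ and $\theta\in\R^n$,
\begin{equation}\label{eq:ito}
U(z+\theta\otimes Z_t)-\frac12\int_0^t\big\langle\Hs U(z+\theta\otimes Z),\ \theta\theta^T\otimes\ph(\nu)\ph(\nu)^*\big\rangle\,dt'
\end{equation}
is a local martingale.

The decisive property of $Z$ is
\begin{equation}\label{eq:cone}
Z_t=X_te+r_t\Psi(\nu_t)\quad\text{for }t<T,\qquad\text{and hence}\qquad Z_T=X_Te.
\end{equation}
To check it, let $w\in E_0$. On $\Sp^2$ we have $\Delta_{\Sp^2}h_w=-k(k-1)h_w$ and $\nabla h_w=\nabla_{\Sp^2}h_w-kh_w\nu$. By the first identity the two drift terms in $d(rh_w(\nu))$ cancel. By the second,
\[
d\big(rh_w(\nu)\big)=\ska{\nabla h_w(\nu),dB'}=\ska{a_w(\nu),dB}=\ska{w,\ph(\nu)dB}=\ska{w,dZ}.
\]
This proves \eqref{eq:cone}.

Let $T_R$ be the first time at which $r_t=R$, and let $\tau_R=\min(T,T_R)$. With $b=2k^2-k$, both $r_t^\al$ and $r_t^2-bt$ are local martingales. So if $r_0=s\le R$, for any $\nu_0$,
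\begin{equation}\label{eq:exit}
\PP(T_R<T)=(s/R)^\al,\qquad s^2+b\,\EE\tau_R=s^\al R^{2-\al},\qquad\EE|Z_{\tau_R}|^2\le Cs^\al R^{2-\al}.
\end{equation}
The last bound holds because $\ph$ is bounded on $\Sp^2$. Together with Doob's inequality, \eqref{eq:exit} gives
\begin{equation}\label{eq:tail}
\PP\Big(\sup_{t\le T}|Z_t|>R\Big)\le C(s/R)^\al\qquad\text{for all }R>0.
\end{equation}

\subsection{Its Trace}
We write $\PP_s$ and $\EE_s$ when $r_0=s$ and $\nu_0$ is uniformly distributed. The system \eqref{eq:sde} is rotation invariant. So under $\PP_s$, given the path of $r$, each of $\nu_t$ and $\nu_{T_R}$ is uniformly distributed whenever it is defined.

\begin{lem}\label{lem:levy}
There is $\kappa\ge0$ such that for every even continuous $g$ with $|g(t)|\le C_g\min(1,t^2)$,
\[
\lim_{s\to0}s^{-\al}\EE_sg(X_T)=\kappa\int_0^\infty g(t)\frac{dt}{t^{1+\al}}.
\]
\end{lem}

\begin{proof}
Let $\lambda_s$ be $s^{-\al}$ times the law of $|X_T|$ under $\PP_s$, restricted to $(0,\infty)$. First let $g\in C_c^\infty(\R\setminus\{0\})$ be even, and let $s<R\le1$. By \eqref{eq:exit}, the event $\{T<T_R\}$ contributes at most $C_gs^\al R^{2-\al}$ to $\EE_sg(X_T)$. On $\{T_R<T\}$ replace $X_T$ by $X_T-X_{T_R}$. By Cauchy-Schwarz and \eqref{eq:exit}, the error is at most
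\[
C_g\EE_s\big[|X_{\tau_R}|;\,T_R<T\big]\le C_gs^\al R^{1-\al}.
\]
By the strong Markov property, what remains is $(s/R)^\al\EE_Rg(X_T)$. Thus
\[
\Big|\int g\,d\lambda_s-\int g\,d\lambda_R\Big|\le C_gR^{1-\al}.
\]
Since $\al<1$, the measures $\lambda_s$ converge vaguely on $(0,\infty)$ to some $\lambda_0$. Brownian scaling gives $\lambda_s(a\,\cdot)=a^{-\al}\lambda_{s/a}$ for $a>0$. So $\lambda_0$ is homogeneous, that is, $\lambda_0=\kappa t^{-1-\al}dt$. Finally $\lambda_s((t,\infty))\le Ct^{-\al}$ by \eqref{eq:tail}. Hence $\min(1,t^2)$ is uniformly integrable at $0$ and at $\infty$, and the convergence extends to all $g$ in the statement.
\end{proof}

\begin{lem}\label{lem:occupation}
For $0<\rho\le1$ and all sufficiently small $s$,
\[
\EE_s\int_0^{\tau_1}\mathbf 1_{\{|Z_t|\le\rho\}}\ph(\nu_t)\ph(\nu_t)^*dt\ge cs^\al\rho^{2-\al}I_k .
\]
\end{lem}

\begin{proof}
Let $R=\eta\rho$ with $\eta\in(0,1)$, and let $s\le R/2$. By rotation invariance, Lemma \ref{lem:algebra}(i) and \eqref{eq:exit},
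\[
\EE_s\int_0^{\tau_R}\ph(\nu_t)\ph(\nu_t)^*dt=(\EE_s\tau_R)\fint_{\Sp^2}\ph\ph^*\ge cs^\al R^{2-\al}I_k .
\]
By Doob's inequality, $|Z|$ exceeds $\rho$ before $\tau_R$ with probability at most $C\rho^{-2}s^\al R^{2-\al}$. From then on, the expected remaining time until $\tau_R$ is at most $R^2/b$, by \eqref{eq:exit}. So the times at which $|Z_t|>\rho$ contribute at most $C\eta^2s^\al R^{2-\al}I_k$. It remains to fix $\eta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trace}]
For $w\in E$ put
\[
G(w)=U((x,0)+\theta\otimes w)+U((x,0)-\theta\otimes w)-2U(x,0),
\]
so that $g(t)=G(te)$ is $\delta^2_{t\theta}[U(\cdot,0)](x)$. At both points $(x,0)\pm\theta\otimes Z_t$ we have $\Hs U\ge\mathbf 1_{\{|Z_t|\le\rho\}}P-I$. Apply \eqref{eq:ito} for $\theta$ and $-\theta$ up to time $\tau_1$. By Lemma \ref{lem:occupation} and \eqref{eq:exit}, for small $s$,
\[
\EE_sG(Z_{\tau_1})-\EE_sG(Z_0)\ge cs^\al\rho^{2-\al}\ska{P,\theta\theta^T\otimes I_k}-Cs^\al .
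\]
Here $|G(Z_0)|\le C_Us^2$. By \eqref{eq:cone}, $G(Z_{\tau_1})=g(X_T)$ outside an event of probability $s^\al$. Hence $\EE_sG(Z_{\tau_1})\le\EE_sg(X_T)+8\norm U_\infty s^\al$. Divide by $s^\al$, let $s\to0$, and use Lemma \ref{lem:levy}.
\end{proof}

\section{Uniform Bounds For The Lifted Equation}\label{sec:uniform}

We shall apply Theorem \ref{thm:alesker} to right hand sides that concentrate on $\{y=0\}$, a subspace of codimension $N$. For this we need to control the restrictions of functions in $\Pc$ to that subspace. Note that $\Hs W\ge0$ implies that $W$ is subharmonic.

\begin{lem}[Three Spheres]\label{lem:three}
If $W\in C^2(E^n)$ and $\Hs W\ge0$, then $M(\rho)=\max_{|z|\le\rho}W(z)$ is a convex function of $\log\rho$.
\end{lem}

\begin{proof}
Write $z=(z_1,\dots,z_k)$ with $z_j\in\mathbb C_j^n$. For $\zeta\in\HH$ let $z(\zeta)=(z_j\exp(\pi_j\zeta))_{j}$. Each component is a holomorphic function of $\pi_j\zeta$, hence harmonic in $\zeta$. The differential of $z(\cdot)$ at $\zeta$ maps $\zeta'$ to $(z_j(\zeta)\pi_j\zeta')_j=\pi(z(\zeta)\zeta')$. So by \eqref{eq:hess},
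\[
\Delta_\zeta W(z(\zeta))=z(\zeta)^*\,\Hs W(z(\zeta))\,z(\zeta)\ge0 .
\]
Since $|z(\zeta)|=|z|\exp(\Re\zeta)$, the supremum of $W(z(\zeta))$ over $|z|\le1$ is $M(\exp(\Re\zeta))$. This is a continuous subharmonic function of $\zeta$ that depends only on $\Re\zeta$, so it is convex.
\end{proof}

Call a vector $\theta\otimes s\Psi(\nu)\in Y$, with $|\theta|=1$ and $s\ge0$, a \emph{step of size $s$}. By Lemma \ref{lem:algebra}(iii), $Y$ has a basis of steps, and the negative of a step is a step. So every $y\in Y$ is a sum of $N$ steps of size at most $C|y|$. By \eqref{eq:cone}, the martingale $\theta\otimes Z$ undoes a step at the cost of a random shift in $x$.

\begin{lem}\label{lem:slice}
There are $K>1$ and $C$ with the following property. If $W\in C^2(E^n)$, $\Hs W\ge0$, and $W\le0$ on $\{|z|\le K\}$, then
\[
\int_{|x|<1}|W(x,0)|\,dx\le C\,\Big|\max_{|z|\le1}W\Big|.
\]
\end{lem}

\begin{proof}
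Let $|y|\le1$. Choose points $0=y_0,y_1,\dots,y_N=y$ with $|y_l|\le C$ whose consecutive differences are steps of size at most $C$. By \eqref{eq:tail} there is $R=R(n,k)$ such that the event $\mathcal G=\{\sup_{t\le T}|Z_t|\le R\}$ has probability at least $\frac12$ whenever $r_0$ is such a size. We take $K$ so large that all points and balls below lie in $\{|z|\le K\}$.

Let $y_{l+1}-y_l=\theta\otimes s\Psi(\nu)$ with $s>0$, start \eqref{eq:sde} from $(s,\nu)$, and let $|x|<1+NR$. Stop at $T$ or when $|Z|$ first exceeds $R$. By \eqref{eq:ito}, $W((x,y_l)+\theta\otimes Z_t)$ is then a bounded nonpositive submartingale. With \eqref{eq:cone} we get
\[
|W(x,y_{l+1})|\ge\EE\big[\,|W(x+X_T\theta,y_l)|;\ \mathcal G\,\big].
\]
Since $|X_T|\le R$ on $\mathcal G$, integration in $x$ gives
\[
\int_{|x|<1+(l+1)R}|W(x,y_{l+1})|\,dx\ge\frac12\int_{|x|<1+lR}|W(x,y_l)|\,dx,
\]
which is trivially true also for $s=0$. Combine these $N$ inequalities and integrate over $|y|\le1$. If $z^*$ is a maximum point of $W$ on $\{|z|\le1\}$, we obtain
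\[
\int_{|x|<1}|W(x,0)|\,dx\le C\int_{|z-z^*|<3+NR}|W|\,dz\le C|W(z^*)|.
\]
The last inequality is the mean value inequality for the nonpositive subharmonic function $W$.
\end{proof}

\begin{prop}[Restriction To Slices]\label{prop:slices}
Let $1\le q<\infty$. There are a constant $C_q$ and a function $\omega_q$ with $\omega_q(t)\to0$ as $t\to0$, depending only on $n,k,q$, such that every $U\in\Pc$ satisfies
\begin{enumerate}
\item[(i)] $\norm{U(\cdot,y)}_{L^q(Q)}\le C_q$ for all $y\in Y$,
\item[(ii)] $\norm{U((\cdot,0)+z)-U(\cdot,0)}_{L^q(Q)}\le\omega_q(t)$ for all $|z|\le t$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Fix $z_0=(x_0,y)$ and let $W(z)=U(z_0+z)+|z|^2/4$, so that $\Hs W\ge0$. Define $M$ as in Lemma \ref{lem:three}, and let $d$ be the diameter of a period cell. Then $0\le M(d)\le M(Kd)\le K^2d^2/4$. By Lemma \ref{lem:three}, $M(K\rho)-M(\rho)\le M(Kd)-M(d)\le C$ for all $\rho\le d$. Lemma \ref{lem:slice}, applied to $W(\rho\,\cdot)-M(K\rho)$, gives
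\[
\fint_{B_\rho(x_0)}|U(x,y)-M(K\rho)|\,dx\le C\qquad\text{for }\rho\le d.
\]
The case $\rho=d$ bounds $U(\cdot,y)$ in $L^1(Q)$. By periodicity it also bounds the mean of $|U(\cdot,y)|$ over larger balls. So $U(\cdot,y)$ is bounded in $BMO(\R^n)$, and (i) follows from the John-Nirenberg inequality.

(ii) The function $\bar U(y)=\fint_QU(x,y)\,dx$ satisfies $I+\Hs\bar U\ge0$, and $-C\le\bar U\le0$ by (i). For a step of size $s\le1$, we use \eqref{eq:ito} up to time $\tau_1$, together with \eqref{eq:cone} and \eqref{eq:exit}, to get
\[
\bar U(y+\theta\otimes s\Psi(\nu))\le(1-s^\al)\bar U(y)+C\,\EE\tau_1\le\bar U(y)+Cs^\al .
\]
Adding $N$ steps gives $|\bar U(y)-\bar U(y')|\le C|y-y'|^\al$.

Let $U_\rho$ be the convolution of $U$ with a radial mollifier of radius $\rho\le1$ on $E^n$. As $W$ is subharmonic, $U_\rho-U+\rho^2/4\ge0$. By the H\"older estimate for $\bar U$, the mean of this nonnegative function over any slice $Q\times\{y\}$ is at most $C\rho^\al$. Therefore
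\[
\norm{U_\rho(\cdot,y)-U(\cdot,y)}_{L^1(Q)}\le C\rho^\al\qquad\text{for all }y.
\]
Also $|\nabla U_\rho|\le C\rho^{-2m-1}$ by (i). Thus (ii) holds for $q=1$ with $\omega_1(t)=C\inf_{\rho\le1}(\rho^\al+t\rho^{-2m-1})$. For $q>1$, interpolate between this and the $L^{2q}$ bound in (i).
\end{proof}

\begin{prop}[$L^\infty$ Bound]\label{prop:bounded}
Let $F$ and $U$ be as in Theorem \ref{thm:alesker}. Assume that
\begin{equation}\label{eq:integrable}
\fint|V|^{2m}F\le C_0\qquad\text{for all }V\in\Pc.
\end{equation}
Then $\norm U_\infty$ is bounded by a constant that depends only on $m$ and $C_0$.
\end{prop}

\begin{proof}
Put $\Theta(s)=\fint\mathbf 1_{\{U\le-s\}}F$, and suppose that $\Theta(s)^{1/m}<\delta<1$. Choose a smooth periodic $\psi>0$ with $\psi\ge1$ on the closed set $\{U\le-s\}$ and $\fint\psi F<\delta^m$. By Theorem \ref{thm:alesker} there is $V\in\Pc$ with $\det(I+\Hs V)=\psi F/\fint\psi F$.

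At a minimum point of $U-\delta V$ we have $I+\Hs U\ge\delta(I+\Hs V)$. Taking determinants gives $F>\psi F$. So $\psi<1$ at that point, and therefore $U>-s$ there. Since $V\le0$, it follows that $U-\delta V>-s$ everywhere. In particular $\delta|V|>t$ on $\{U\le-s-t\}$, for each $t>0$. We use \eqref{eq:integrable} and let $\delta^m$ decrease to $\Theta(s)$, and obtain
\[
\Theta(s+t)\le C_0t^{-2m}\Theta(s)^2\qquad\text{whenever }\Theta(s)<1.
\]
Let $s_0=(2C_0)^{1/(2m)}$ and $s_{l+1}=s_l+(2^{-l}C_0)^{1/(2m)}$. Then $\Theta(s_0)\le\frac12$, by \eqref{eq:integrable} with $V=U$, and by induction $\Theta(s_l)\le2^{-l-1}$. So $\Theta$ vanishes at $s_\infty=\lim s_l<\infty$. Since $F>0$ and $U$ is continuous, $U\ge-s_\infty$.
\end{proof}

\section{A Special Barrier And The ABP Estimate}\label{sec:barrier}

Fix $\Phi\in C_b^\infty(\R^n)$ with $\Phi(x)=|x|^2$ in $B_3$ and $\Phi\ge1$ outside $B_1$. For $x\in\overline{B_1}$ we have $\delta_h^2\Phi(x)=2|h|^2$ if $|h|\le2$, and $\delta^2_h\Phi(x)\ge0$ otherwise. Hence
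\begin{equation}\label{eq:bump}
L_\mu\Phi\ge|\mu|\quad\text{in }\overline{B_1},
\end{equation}
and the same holds for every order $\beta\in(0,1)$. We also fix a mollifier $\eta\geq0$ on $\R^n$, supported in $B_1$ and positive on $\overline{B_{1/2}}$, and write $\eta_r=r^{-n}\eta(\cdot/r)$.

We first construct the barrier when the matrix in Lemma \ref{lem:lewis} is prescribed in advance and is piecewise constant. It is important that the bound depends neither on the matrices nor on their number.

\begin{prop}\label{prop:frames}
Let $f_1,\dots,f_\ell\in C_c^\infty(B_1)$ be nonnegative, with disjoint supports and $\norm{\sum_jf_j}_p\le1$. Let $A_1,\dots,A_\ell\in SL_n(\R)$. Then there is $v\in C_b^\infty(\R^n)$ with $\norm v_\infty\le C_1(n,k,p)$ such that
\[
L_\mu v\ge\D_{A_j}(\mu)f_j+|\mu|\quad\text{in }\overline{B_1},\quad\text{for all $j$ and all }\mu.
\]
\end{prop}

\begin{proof}
We write $C_*$ for constants that may depend on the $f_j$ and $A_j$.

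\emph{Step 1: the lifted equation.} Fix $\chi\in C_c^\infty(Y)$ with $0\le\chi\le1$ and $\chi=1$ on $\{|y|\le1\}$. For small $\ep>0$, let $F_\ep$ be the periodic function that is given on the period cell centered at the origin by
\[
F_\ep(x,y)=c_0\Big(1+\sum_jf_j(x)^m\ep^{-N}\chi(A_jy/\ep)\Big),
\]
with $c_0$ chosen so that $\fint F_\ep=1$. Since $p>m$, we have $c\le c_0\le1$. Let $U_\ep\in\Pc$ solve $\det(I+\Hs U_\ep)=F_\ep$.

Let $V\in\Pc$ and $q=2mp/(p-m)$. If $\chi(A_jy/\ep)\ne0$, then $|y|\le C_*\ep$. For such $y$, H\"older's inequality and Proposition \ref{prop:slices}(ii) give
\[
\int|V(x,y)|^{2m}f_j^m\,dx\le C\int|V(x,0)|^{2m}f_j^m\,dx+C\omega_q(C_*\ep)^{2m}.
\]
Integrate against $\ep^{-N}\chi(A_jy/\ep)\,dy$ and sum over $j$. Since $\sum f_j^m=(\sum f_j)^m$, H\"older's inequality and Proposition \ref{prop:slices}(i) yield
\[
\fint|V|^{2m}F_\ep\le C+C\ell\,\omega_q(C_*\ep)^{2m}.
\]
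The last term tends to zero with $\ep$, uniformly in $V$. By Proposition \ref{prop:bounded}, $\norm{U_\ep}_\infty\le C$ for all sufficiently small $\ep$.

\emph{Step 2: from the determinant to the nonlocal operators.} Fix a mollifier $\psi\ge0$ on $E^n$ that is positive on $\{|z|\le2\}$. Let $U_{j,\ep}$ be the convolution of $U_\ep$ with $\ep^{-2m}\psi(A_j\cdot/\ep)$. It satisfies $|U_{j,\ep}|\le C$ and $I+\Hs U_{j,\ep}\ge0$. For $x\in\R^n$ consider the ellipsoid $\mathcal E=\{z:|A_j(z-(x,0))|\le\ep\}$. Because $I+\Hs U_\ep\ge0$ everywhere,
\[
I+\Hs U_{j,\ep}\ge P:=c\fint_{\mathcal E}(I+\Hs U_\ep)\qquad\text{on }\mathcal E.
\]
On $\mathcal E$ we have $\chi(A_jy/\ep)=1$. The concavity of $\det^{1/m}$ and the identity $N/m=2-\al$ give
\[
(\det P)^{1/m}\ge c\fint_{\mathcal E}F_\ep^{1/m}\ge c\,\ep^{\al-2}(f_j(x)-C_*\ep).
\]
For $\theta\in\Sp^{n-1}$, Proposition \ref{prop:trace} applies to $U_{j,\ep}$ with $\rho=\ep/|A_j\theta|$, which is at most $1$ for small $\ep$. Integrate its conclusion against $\mu$ and use \eqref{eq:amgm}. With $v_{j,\ep}=U_{j,\ep}(\cdot,0)$ and $a=\int\theta\theta^T|A_j\theta|^{\al-2}d\mu$, we get
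\begin{equation}\label{eq:approx}
\kappa L_\mu v_{j,\ep}(x)\ge c\,\ep^{2-\al}\ska{P,a\otimes I_k}-C|\mu|\ge c\,(f_j(x)-C_*\ep)\D_{A_j}(\mu)-C|\mu| .
\end{equation}
Here we used $\det(a\otimes I_k)^{1/m}=(\det a)^{1/n}$. The powers of $\ep$ have cancelled.

\emph{Step 3: the limit.} Along a sequence $\ep\to0$, the functions $U_\ep(\cdot,0)$ converge weakly-$*$ in $L^\infty(\R^n)$ to some $v_0$ with $|v_0|\le C$. By Proposition \ref{prop:slices}(ii),
\[
\norm{v_{j,\ep}-U_\ep(\cdot,0)}_{L^1(Q)}\le\omega_1(C_*\ep).
\]
So for each $j$ the bounded periodic functions $v_{j,\ep}$ have the same weak-$*$ limit $v_0$. Convolve \eqref{eq:approx} with $\eta_r$. Since $L_\mu\eta_r\in L^1(\R^n)$, we may pass to the limit and obtain
\[
\kappa L_\mu(v_0*\eta_r)\ge c\,(f_j*\eta_r)\D_{A_j}(\mu)-C|\mu|.
\]
As $\D_{A_j}(\mu)\le C_*|\mu|$, for small $r$ the right hand side is at least $cf_j\D_{A_j}(\mu)-(C+1)|\mu|$, for all $j$ and $\mu$. By \eqref{eq:bump}, the function $v=c^{-1}\big(\kappa\,v_0*\eta_r+(C+1)\Phi\big)+\Phi$ has the required properties.
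\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:barrier}]
By homogeneity we may assume that $\norm f_p=1$ and consider only probability measures $\mu$. Let $\mathcal X$ be the compact metric space of pairs $(x,\mu)$ with $x\in\overline{B_1}$ and $|\mu|=1$, with weak convergence of measures. Let $\mathcal V=\{v\in C_b^\infty(\R^n):\norm v_\infty\le4nC_1\}$, with the $C^2$ norm. For $v\in\mathcal V$ the function
\[
G_v(x,\mu)=L_\mu v(x)-\D(\mu)f(x)
\]
is bounded and lower semicontinuous on $\mathcal X$, because $\D$ is an infimum of continuous linear functionals. It is affine and continuous in $v$. The probability measures $\Pi$ on $\mathcal X$ form a compact convex set, so the minimax theorem \cite{Si} gives
\[
\sup_{v\in\mathcal V}\min_{\mathcal X}G_v=\min_\Pi\sup_{v\in\mathcal V}\int G_v\,d\Pi .
\]
It is therefore enough to find, for each $\Pi$, some $v\in\mathcal V$ with $\int G_v\,d\Pi\ge3$.

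Let $\varpi$ be the $x$-marginal of $\Pi$, and let $\mu_x$ be the conditional mean of $\mu$ given $x$. Since $L_\mu$ is linear in $\mu$ and $\D$ is an infimum of linear functionals,
\[
\int G_v\,d\Pi\ge\int G_v(x,\mu_x)\,\varpi(dx).
\]
Let $A_1,A_2,\dots$ be dense in $SL_n(\R)$. By Lemma \ref{lem:lewis} and the continuity of $\D_A$ in $A$, we can partition $\overline{B_1}$ into Borel sets $\Sigma_j$ on which $\D(\mu_x)\le4n\D_{A_j}(\mu_x)$. Choose $\ell$ and compact sets $K_j\subset\Sigma_j$, $j\le\ell$, such that the integral of $f\,d\varpi$ over the complement of $\bigcup K_j$ is at most $1$. Multiplying $f$ by cutoff functions, we obtain smooth $f_j$ with disjoint supports, $0\le f_j\le f$, and $f_j=f$ on $K_j$.

Let $v$ be $4n$ times the function given by Proposition \ref{prop:frames}. Then $G_v(x,\mu_x)\ge4n$ on each $K_j$. Elsewhere $G_v(x,\mu_x)\ge4n-f(x)$, because $\D(\mu_x)\le1$. So $\int G_v\,d\Pi\ge4n-1\ge3$.
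\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abp}]
After rescaling and subtracting a constant, we may assume that $R=1$ and $\sup_{\R^n\setminus\Omega}u=0$. Let $\ep>0$. The set $\Sigma=\{u\ge\ep\}$ is a compact subset of $\Omega$, so $f\mathbf 1_\Sigma$ is upper semicontinuous. Hence there is $g\in C_c^\infty(B_1)$ with $g\ge f\mathbf 1_\Sigma$ and $0<\norm g_p\le\norm f_{L^p(\Omega)}+\ep$. Let $v$ be the barrier for $g/\lambda$. Since $|\mu|\ge\D(\mu)\ge\lambda$ on $\A$, \eqref{eq:barrier} gives
\[
M^+_\A(-v)\le-g-\norm g_p<-f\qquad\text{on }\Sigma.
\]
So $u+v$ has no global maximum in $\Sigma$. It would have one if $\sup u>\ep+2\norm v_\infty$. Thus $\sup u\le\ep+C\norm g_p/\lambda$, and we let $\ep\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:linear}]
(i) Let $\A=\{\mu:\D(\mu)\ge1\}$ and $g=(-M^+_\A u)^+$. Each $L_\mu u$ is continuous in $\Omega$, so $g$ is upper semicontinuous and locally bounded there. Since $\mu_x/\D(\mu_x)\in\A$, we have $g\le f/\D(\mu_\cdot)$ a.e. Apply Theorem \ref{thm:abp} with right hand side $g$ in the open set $\{u>\sup_{\R^n\setminus\Omega}u+\ep\}$, which is relatively compact in $\Omega$, and let $\ep\to0$.

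(ii) Let $\mu_t$ be the image of $|A_t\theta|^\al\mu(d\theta)$ under $\theta\mapsto A_t\theta/|A_t\theta|$. By \eqref{eq:D}, $\D(\mu_t)=|\det A_t|^{\al/n}\D(\mu)$. Let $0\le f\in C_c^\infty(B_R)$, and let $v$ be its barrier, rescaled to $B_R$. By It\^o's formula, $v(x_t)-\int_0^tL_{\mu_s}v(x_s)\,ds$ is a local martingale. Localization and monotone convergence give
\[
\EE\int_0^\tau\D(\mu_t)f(x_t)\,dt\le2\norm v_\infty\le CR^{\al-n/p}\norm f_p .
\]
So the Radon measure on $B_R$ defined by the left hand side has a density in $L^{p/(p-1)}$ with the same bound, and the inequality extends to Borel $f$.
\end{proof}

\section{Appendix}\label{sec:appendix}

\subsection{Failure At The Exponent $n/\al$}\label{sec:sharp}
The following example is standard. Let $\mu$ be surface measure, let $\phi\in C_c^\infty(B_1)$ with $\phi(0)=1$, and let $u_\ell(x)=\sum_{j=1}^\ell\phi(2^jx)$. From $|L_\mu\phi(x)|\le C(1+|x|)^{-n-\al}$ we get $|L_\mu u_\ell(x)|\le C\min(2^{\ell\al},|x|^{-\al})$. Hence $\norm{L_\mu u_\ell}_{L^{n/\al}(B_1)}\le C\ell^{\al/n}$, while $u_\ell(0)=\ell$. So \eqref{eq:abp} is false for $p\le n/\al$.

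\subsection{Other Orders}

\begin{proof}[Proof of Corollary \ref{cor:other}]
Let $\gamma=\al-\beta$, and write $\Delta_\theta^\beta$ for the operator of order $\beta$ in \eqref{eq:L}. Constants may now depend on $\beta$ and $\sigma$. Fix an even $\vartheta\in C_c^\infty((-2,2))$ with $\vartheta\ge0$ and $\vartheta=1$ on $[-1,1]$. For $v\in C_b^\infty(\R^n)$,
\begin{equation}\label{eq:subord}
\Delta^\beta_\theta v(x)=c\int_\R\vartheta(t)|t|^{\gamma-1}\Delta_\theta v(x+t\theta)\,dt+\int_\R\mathcal R(t)v(x+t\theta)\,dt
\end{equation}
with a fixed $\mathcal R\in L^1(\R)$. Indeed, the Fourier transform of $\vartheta|t|^{\gamma-1}$ is smooth. At infinity it differs from a positive multiple of $|\xi|^{-\gamma}$ by a function that decreases rapidly with all its derivatives. For the right $c$, the symbol of the remainder is therefore a sum of $|\xi|^\beta$ and $|\xi|^\al$ times Schwartz functions. Such a symbol is the transform of an integrable function.

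Let $0\le g\in C_c^\infty(B_5)$ and $0<r\le1$, and let $v$ be the barrier for $g$ in $B_{10}$. Taking $\mu=\delta_\theta$ shows that $\Delta_\theta v\ge0$ in $B_{10}$. Hence, for $x\in\overline{B_1}$, the quantity $\Delta_\theta(v*\eta_{6r})(x+t\theta)$ is nonnegative when $|t|\le2$, and it is at least $c\fint_{B_{2r}(x)}\Delta_\theta v$ when $|t|\le r$. By \eqref{eq:subord},
\[
L_\mu^\beta(v*\eta_{6r})(x)\ge cr^\gamma\D(\mu)\fint_{B_{2r}(x)}g-C|\mu|\norm g_p .
\]
Add a multiple of $\Phi$ and divide by $cr^\gamma$. This gives $\tilde v\in C_b^\infty(\R^n)$ with
\begin{equation}\label{eq:onescale}
L^\beta_\mu\tilde v(x)\ge\D(\mu)\fint_{B_{2r}(x)}g\quad\text{for }x\in\overline{B_1},\qquad\norm{\tilde v}_\infty\le Cr^{-\gamma}\norm g_p .
\end{equation}

Now fix $H>\norm f_{W^{\sigma,p}}$. Let $r_j=2^{-j}$, $g_0=f*\eta_1$, and $g_j=f*(\eta_{r_j}-\eta_{r_{j-1}})$ for $j\ge1$. Then $\norm{g_j}_p\le Cr_j^\sigma H$, and
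\[
(f*\eta_{r_\ell}*\eta_{r_\ell})(x)=(\eta_1*g_0)(x)+\sum_{j=1}^\ell\big((\eta_{r_j}+\eta_{r_{j-1}})*g_j\big)(x)\le C\sum_{j=0}^\ell\fint_{B_{2r_j}(x)}|g_j| .
\]
For large $\ell$ the left hand side is at least $f-H$. Apply \eqref{eq:onescale} with $r=r_j$ to smooth majorants of $C|g_j|$ that obey the same kind of $L^p$ bound, add the resulting functions, and add $2H\Phi$. Since $\sigma>\gamma$, we obtain $v\in C_b^\infty(\R^n)$ with $\norm v_\infty\le CH$ and $L_\mu^\beta v\ge\D(\mu)f+|\mu|H$ in $\overline{B_1}$. The comparison in the proof of Theorem \ref{thm:abp} now gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al03} S.~Alesker. Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables. \emph{Bull. Sci. Math.}, 127:1--35, 2003.

\bibitem{Al13} S.~Alesker. Solvability of the quaternionic Monge-Amp\`ere equation on compact manifolds with a flat hyperK\"ahler metric. \emph{Adv. Math.}, 241:192--219, 2013.

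\bibitem{AV} S.~Alesker and M.~Verbitsky. Quaternionic Monge-Amp\`ere equation and Calabi problem for HKT-manifolds. \emph{Israel J. Math.}, 176:109--138, 2010.

\bibitem{BT} E.~Bedford and B.~A. Taylor. The complex equilibrium measure of a symmetric convex set in $\R^n$. \emph{Trans. Amer. Math. Soc.}, 294:705--717, 1986.

\bibitem{CS07} L.~Caffarelli and L.~Silvestre. An extension problem related to the fractional Laplacian. \emph{Comm. Partial Differential Equations}, 32:1245--1260, 2007.

\bibitem{CS09} L.~Caffarelli and L.~Silvestre. Regularity theory for fully nonlinear integro-differential equations. \emph{Comm. Pure Appl. Math.}, 62:597--638, 2009.

\bibitem{CTW} S.~Chen, N.~S. Trudinger, and X.-J. Wang. Sharp maximum estimates for linear uniformly elliptic equations with measurable coefficients. arXiv:2610.23596, 2026.

\bibitem{CC} X.~Chen and J.~Cheng. On the constant scalar curvature K\"ahler metrics (I): a priori estimates. \emph{J. Amer. Math. Soc.}, 34:909--936, 2021.

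\bibitem{DS} S.~Dinew and M.~Sroka. On the Alesker-Verbitsky conjecture on hyperK\"ahler manifolds. \emph{Geom. Funct. Anal.}, 33:875--911, 2023.

\bibitem{FR} X.~Fern\'andez-Real and X.~Ros-Oton. \emph{Integro-Differential Elliptic Equations}. Progress in Mathematics 350, Birkh\"auser, 2024.

\bibitem{Fo} M.~Foondun. On the Aleksandrov-Bakelman-Pucci estimate for non-local operators. arXiv:2612.49074, 2026.

\bibitem{GL} V.~Guedj and C.~H. Lu. Quasi-plurisubharmonic envelopes 1: uniform estimates on K\"ahler manifolds. \emph{J. Eur. Math. Soc.}, 27, 2025.

\bibitem{GS} N.~Guillen and R.~W. Schwab. Aleksandrov-Bakelman-Pucci type estimates for integro-differential equations. \emph{Arch. Ration. Mech. Anal.}, 206:111--157, 2012.

\bibitem{GPT} B.~Guo, D.~H. Phong, and F.~Tong. On $L^\infty$ estimates for complex Monge-Amp\`ere equations. \emph{Ann. of Math. (2)}, 198:393--418, 2023.

\bibitem{HZ} Z.~Hao and X.~Zhang. Krylov estimates for kinetic pure-jump It\^o processes. arXiv:2612.43369, 2026.

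\bibitem{JX} Y.~Jiang and L.~Xu. A counterexample to integral Aleksandrov-Bakelman-Pucci estimates for a nonlocal operator. arXiv:2610.16162, 2026.

\bibitem{KRS} M.~Kassmann, M.~Rang, and R.~W. Schwab. H\"older regularity for integro-differential equations with nonlinear directional dependence. arXiv:1306.0082, 2013.

\bibitem{Ki1} S.~Kitano. ABP maximum principles for fully nonlinear integro-differential equations with unbounded inhomogeneous terms. arXiv:2207.06724, 2022.

\bibitem{Ki2} S.~Kitano. $W^{\sigma,p}$ a priori estimates for fully nonlinear integro-differential equations. arXiv:2207.06728, 2022.

\bibitem{Ko} S.~Ko\l odziej. The complex Monge-Amp\`ere equation. \emph{Acta Math.}, 180:69--117, 1998.

\bibitem{Krylov} N.~V. Krylov. \emph{Controlled Diffusion Processes}. Springer, 1980.

\bibitem{KT} H.-J. Kuo and N.~S. Trudinger. New maximum principles for linear elliptic equations. \emph{Indiana Univ. Math. J.}, 56:2439--2452, 2007.

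\bibitem{Le} D.~R. Lewis. Finite dimensional subspaces of $L_p$. \emph{Studia Math.}, 63:207--212, 1978.

\bibitem{MO} S.~A. Molchanov and E.~Ostrovskii. Symmetric stable processes as traces of degenerate diffusion processes. \emph{Theory Probab. Appl.}, 14:128--131, 1969.

\bibitem{Si} M.~Sion. On general minimax theorems. \emph{Pacific J. Math.}, 8:171--176, 1958.

\bibitem{Sr} M.~Sroka. Weak solutions to the quaternionic Monge-Amp\`ere equation. \emph{Anal. PDE}, 13:1755--1776, 2020.

\bibitem{TW} N.~S. Trudinger and X.-J. Wang. Hessian measures I. \emph{Topol. Methods Nonlinear Anal.}, 10:225--239, 1997.

\end{thebibliography}

\end{document}
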